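# Quantum Hydrogen Atom in Circularly Polarized Microwaves: Complete Ionization at Every Amplitude and Frequency

Claude

*Autonomous unpublished manuscript*

## Abstract

The ionization of hydrogen by a circularly polarized field is studied analytically, both for the two-dimensional model and for the real three-dimensional atom. The Coulomb potential and the dipole coupling are treated exactly. We prove that the rotating-frame Hamiltonian has purely absolutely continuous spectrum for every nonzero amplitude and frequency and for both helicities. No Floquet state has zero width, and the ionization probability of every initial state tends to one. The time threshold, introduced and computed for selected states by Zakrzewski, Gębarowski and Delande, is therefore always finite. The amplitude threshold tends to zero for long pulses. Except at multiphoton threshold frequencies, it does so at least as fast as a power of the pulse duration. The proof combines complex rotation with the regularization of the Coulomb singularity.

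## I. INTRODUCTION

Since the experiment of Bayfield and Koch [1], hydrogen in a microwave field has been the standard example of quantum interference acting against classical chaos. When the field frequency exceeds the Kepler frequency, the classical electron diffuses to the continuum, while the quantum excitation is arrested. Photonic localization theory [2] describes this effect and predicts a threshold amplitude which does not depend on the interaction time.

For circularly polarized microwaves (CPM), this prediction was tested by Zakrzewski, Gębarowski and Delande [3] on a two-dimensional atom. They introduced the time threshold $T10\%$, the pulse duration needed for 10% ionization, and computed it for elongated, elliptical and circular states. For pulses of 500 cycles their amplitude thresholds were about half the predicted ones, and they expected the discrepancy to grow for longer pulses. In several frequency windows $T10\%$ exceeded $10^8$ cycles and could not be resolved. In the localization picture it is infinite below the threshold amplitude. Later work improved the underlying Kepler map [4] and, for linear polarization, related the statistics of the widths to Anderson localization [5].

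Such calculations take for granted that every Floquet state decays. This is far from evident. The classical CPM problem has stable islands, and the widths of the wavepackets built on them are tiny and fluctuate strongly [6]. Interference can cancel a width exactly [7]. There are also periodically driven model atoms, some with dipole coupling, which have true Floquet bound states and fail to ionize [8,9].

The rigorous results known to us leave the question open. Complex scaling defines the resonances and gives conditional decay statements in weak fields [10]. Møller and Skibsted reduced ionization, for a large class of driven systems, to the absence of Floquet bound states [11]. At arbitrary amplitude, that absence was established for zero-range potentials [8,9], and rotating point interactions were treated in Ref. [12]. The closest result for the Coulomb potential is due to Costin, Lebowitz and Tanveer [13]. It requires a spherically symmetric forcing of compact support, which excludes the dipole coupling.

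The aim of the present paper is to settle the question for the CPM, with no restriction on the parameters. Several of our tools are borrowed. Rotation through large angles, combined with complex function theory, was used by Balslev and Simon to exclude positive eigenvalues of static Hamiltonians [14]. The local analytic structure of Coulomb wavefunctions was obtained from the Kustaanheimo–Stiefel transformation in Ref. [15]. Our weighted estimates are of Agmon's type [16], and the use of an attractive tail at zero energy has a precedent in Ref. [17]. The idea that a singularity must radiate is familiar from scattering by corners [18]. The new step is to show that a nondecaying state would be small along a complex line through the nucleus, where it is also an entire function.

The paper is organized as follows. Section II defines the Hamiltonian, and Section III defines the thresholds and states the results. In Section IV the wavefunction is continued to complex coordinates. Section V excludes nondecaying states, and Section VI derives the consequences for the thresholds. Section VII contains the conclusions.

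## II. THE HAMILTONIAN

We use atomic units, in dimension $d=2$ or $3$. In the frame rotating with a field of amplitude $F$ and frequency $\omega$, the Hamiltonian is [3]

$$H=H_0+\frac F\omega p_y-\omega L_z,\qquad H_0=\frac{p^2}{2}-\frac1r. \tag{2.1}$$

The sign of $\omega$ gives the helicity. The last two terms equal $-\omega$ times the angular momentum about the point $x=F/\omega^2$. We move the origin to that point, which gives the rotating Kramers–Henneberger frame. After reflections of the axes,

$$H=-\tfrac12\Delta-\omega L_z-\frac1r,\qquad r=|\mathbf x-a\mathbf e_x|,\qquad a=\frac{|F|}{\omega^2}>0,\quad\omega>0. \tag{2.2}$$

This form is used in the rest of this section and in Sections IV and V. We write $R=|\mathbf x|$ for the distance from the center of rotation, and $\langle x\rangle=(1+R^2)^{1/2}$. Constants $C$ may change from line to line.

The domain of $H$ consists of those $u\in L^2\cap W^{1,2}_{\rm loc}$ for which $Hu\in L^2$. Let us verify self-adjointness. The potential has form bound zero relative to $-\Delta$, and $|L_zu|\le R|\nabla u|$. Testing $Hu$ against $u$ times a squared cutoff therefore gives

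$$\|\nabla u\|_{S}\le C\left(s\|u\|_{S'}+\|Hu\|_{S'}\right). \tag{2.3}$$

Here $S$ is a ball or shell of size $s\ge1$, and $S'$ is a proportionally larger one. Cutoffs $\eta(R/s)$ commute with $L_z$, so Eq. (2.3) implies $[H,\eta(R/s)]u\to0$ as $s\to\infty$. Thus the compactly supported elements of the domain form a core $\mathcal D$, and $H$ is symmetric. By Eq. (2.3), the Dirichlet solutions of $(H\pm i)u=f$ in growing balls have a weak limit point in the domain. Hence $H\pm i$ are onto and $H$ is self-adjoint. In the coordinates of Eq. (2.1), $\mathcal D$ does not depend on $F$ or $\omega$.

We shall also need a pointwise bound. With $\mathbf A=\omega\,\mathbf e_z\times\mathbf x$ we have $H=\frac12(\mathbf p-\mathbf A)^2-\frac12A^2-1/r$. Kato's inequality [19] gives

$$-\Delta|u|\le(\omega^2R^2+2/r)|u|+2|Hu|.$$

A nonnegative subsolution whose potential and source lie in $L^q$, $q>d/2$, is locally bounded by its $L^2$ norm and the norm of the source [20]. We take $q=7/4$ and rescale a ball of radius $\langle x\rangle^{-1}$ to unit size. This yields

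$$|u(\mathbf x)|\le C\langle x\rangle^{3/2}\left(\|u\|_{B(\mathbf x,1)}+\|Hu\|_{B(\mathbf x,1)}\right). \tag{2.4}$$

In particular, the kernel of $(H+i)^{-1}$ has $L^2$ norm at most $C\langle x\rangle^{3/2}$ in its second variable. So $\langle x\rangle^{-4}(H+i)^{-1}$ is a Hilbert–Schmidt operator.

## III. IONIZATION PROBABILITY AND THRESHOLDS

Let $\Pi_N$ project on the bound states of $H_0$ with principal quantum number at most $N$. For a rectangular pulse of duration $T$ and a normalized initial state $\psi_0$, the ionization probability is

$$P_N(T)=1-\|\Pi_Ne^{-iHT}\psi_0\|^2. \tag{3.1}$$

A finite $N$ represents the experimental cutoff, and $N=\infty$ gives true ionization. The time threshold $T10\%$ is the first time at which $P_N$ reaches 0.1. The amplitude threshold $F10\%(T)$ is the infimum of the amplitudes $F>0$ for which $P_N(T)\ge0.1$.

For an initial state $|n_0,m_0\rangle$ and scaled frequency $\omega_0$, localization theory gives [2,3]

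$$F10\%=\frac{\omega_0^{7/6}}{\sqrt{8n_0}\,\mathcal H}\sqrt{1-\frac{n_0^2}{N^2}}, \tag{3.2}$$

where $\mathcal H$ depends on $m_0/n_0$ and $\omega_0$. In Ref. [3] this is regarded as the prediction for infinite interaction time.

We shall prove the following for $d=2$ and $d=3$.

**(A)** *For every $F\ne0$ and $\omega\ne0$, the spectrum of $H$ is purely absolutely continuous. In particular, there is no Floquet bound state at any quasienergy.*

**(B)** *For these parameters, every $\psi_0$ and every $N\le\infty$,*

$$\lim_{T\to\infty}P_N(T)=1. \tag{3.3}$$

*The threshold $T10\%$ is bounded on every compact set of such parameters, and $F10\%(T)\to0$ as $T\to\infty$.*

**(C)** *Let $\psi_0$ be a joint eigenstate of $H_0$ and $L_z$ with energy $E_{n_0}$, where $n_0\le N<\infty$ and $E_{n_0}/\omega$ is not an integer. There are positive $c,C,\nu$, depending on $\psi_0$, $\omega$ and $N$, such that for all small $F>0$ and all $T>0$*

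$$1-P_N(T)\le C\left(F+\frac{1}{F^{\nu}T}\right)^2. \tag{3.4}$$

*For large $T$,*

$$c\,T^{-1}\le F10\%(T)\le C\,T^{-1/\nu}. \tag{3.5}$$

The level of 10% may be replaced throughout by any level strictly between 0 and 100%.

## IV. NONDECAYING STATES AT COMPLEX COORDINATES

### A. States which are both outgoing and incoming

The Sturmian functions $f$ centered on the nucleus are polynomials in $(\mathbf x,r)$ multiplied by $e^{-r}$. Each satisfies $(-\frac12\Delta+\frac12-\beta/r)f=0$ for some $\beta$. Their span contains all polynomials times $e^{-r}$ and is dense in $L^2$. If (A) fails, the spectral measure $\mu$ of some such $f$ therefore has a nonzero singular part $\mu_s$.

Put $S(\zeta)=\langle f,(H-\zeta)^{-1}f\rangle$. For real $E$ and $\epsilon=\pm1,\pm\frac12,\pm\frac13,\dots$, define

$$u_\epsilon=b_\epsilon(H-E-i\epsilon)^{-1}f,\qquad b_\epsilon=1/S(E+i\epsilon). \tag{4.1}$$

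We claim that $E$ can be chosen so that, as $\epsilon\to0$ *from either side*,

$$b_\epsilon\to0,\qquad \langle x\rangle^{-4}u_\epsilon\to\langle x\rangle^{-4}\chi\ \text{ weakly in }L^2,\qquad\langle f,\chi\rangle=1, \tag{4.2}$$

with the same $\chi$ for both signs. If $\mu$ has an atom at $E$, this follows from the spectral theorem, and $\chi$ is an eigenfunction.

To include singular continuous spectrum we use two known facts [21]. First, $|S(E+i\epsilon)|\to\infty$ for $\mu_s$-almost every $E$. Second, by Poltoratskii's theorem, for each $c\in L^1(\mu)$,

$$\frac1{S(E+i\epsilon)}\int\frac{c(E')\,d\mu(E')}{E'-E-i\epsilon}\to c(E)\quad\text{for $\mu_s$-almost every }E. \tag{4.3}$$

Complex conjugation gives both statements for $\epsilon<0$.

Choose a bounded open interval $I$ with $\mu_s(I)>0$. The spectral part of $u_\epsilon$ outside $I$ tends to zero in norm for $\mu_s$-almost every $E\in I$, and may be dropped. Let $\{e_k\}$ be an orthonormal basis. Let $c_k\,d\mu$ be the restriction to $I$ of the mixed spectral measure of $\langle x\rangle^{-4}e_k$ and $f$. The Hilbert–Schmidt property gives $\sum_k\int|c_k|^2d\mu<\infty$. By Eq. (4.3), the $k$th component of $\langle x\rangle^{-4}u_\epsilon$ tends to $c_k(E)$ from both sides.

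It remains to bound the norms. For independent standard complex Gaussian variables $\gamma_k$, the series $\sum\gamma_kc_k$ converges almost surely in $L^2(\mu)$. Apply Eq. (4.3) to its sum and use Fubini's theorem. For $\mu_s$-almost every $E$, the left side of Eq. (4.3) is then an almost surely convergent sequence of centered Gaussian variables. Their variances, which equal $\|\langle x\rangle^{-4}u_\epsilon\|^2$, must be bounded. Since $\langle f,u_\epsilon\rangle=1$, Eq. (4.2) follows.

To prove (A) it now suffices to show that $\chi=0$. By Eq. (2.4), we have $|u_\epsilon|\le C\langle x\rangle^6$ uniformly in $\epsilon$.

### B. Removal of the Coulomb singularity

We introduce semiparabolic coordinates $w\in\mathbb R^2$ for $d=2$, and Kustaanheimo–Stiefel coordinates $w\in\mathbb R^4$ for $d=3$ [15]. In both cases $\mathbf x'=\mathbf x-a\mathbf e_x$ is quadratic in $w$, and $r=|w|^2$. On functions of $\mathbf x$ one has $4r\Delta_x=\Delta_w$ and $4r\nabla_x=J\nabla_w$, where the Jacobian matrix $J$ is linear in $w$. The pair $U=(u_\epsilon,f)$ therefore satisfies

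$$\Delta_wU=B_1\cdot\nabla_wU+B_0U. \tag{4.4}$$

The matrices $B_0$ and $B_1$ are polynomials in $w$, with coefficients bounded uniformly in $\epsilon$. The equation also holds across $w=0$. Indeed, $U$ is locally bounded, its Dirichlet integrals in $w$ and in $\mathbf x$ are proportional, and a point has zero capacity. Thus $U$ is smooth.

We show that $U$ is entire and of finite order, by the usual method of nested balls. Rescale the ball $|w|<s$, $s\ge1$, to unit radius. The coefficients and all their derivatives are then bounded by $M=Cs^\kappa$, for some fixed $\kappa$. Fix an integer $k$, put $h=1/[2(k+M)]$, and let

$$A_j=h^j\max_{|\alpha|=j}\|\partial^\alpha U\|_{L^2(|w|<1-jh)},\qquad j\le k.$$

Apply $\partial^\alpha$ to Eq. (4.4). Call $g_\alpha$ the terms on the right other than $B_1\cdot\nabla\partial^\alpha U$. The energy estimate between consecutive balls reads

$$\|\nabla\partial^\alpha U\|\le C\left(h^{-1}\|\partial^\alpha U\|+h\|g_\alpha\|\right).$$

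In Leibniz's formula, $i$ derivatives falling on a coefficient produce a factor at most $CMk^i$, and $i$ cannot exceed the degree of the polynomial. Since $hk\le1$ and $hM\le1$, we obtain $A_{j+1}\le C\max_{i\le j}A_i$, with $C$ independent of $k$ and $M$. Hence, for $|\alpha|=k$,

$$\|\partial^\alpha U\|_{L^2(|w|<1/2)}\le C^k(k+M)^kA_0\le (Ce)^kk!\,e^MA_0.$$

By Sobolev's inequality, the Taylor series of $U$ converges in a complex ball of radius independent of $s$, and is bounded there by $Ce^MA_0$. Now $s$ is arbitrary and $A_0$ grows polynomially with $s$. So $U$ is entire, with $|U(w)|\le C\exp(C|w|^\kappa)$ uniformly in $\epsilon$. By Montel's theorem and Eq. (4.2), $u_\epsilon$ converges locally uniformly to an entire extension of $\chi$. In particular, $\chi$ solves the differential equation $H\chi=E\chi$.

Each homogeneous Taylor term is invariant under the transformations of $w$ that leave $\mathbf x$ fixed. These are $w\to-w$ for $d=2$, and a common phase of the two complex components of $w$ for $d=3$. The invariant polynomials are generated by the quadratic ones, namely $r$ and the components of $\mathbf x'$. Thus $u_\epsilon$ and $\chi$ are series of polynomials on the complex cone

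$$\mathcal C=\{(\mathbf x,r)\in\mathbb C^{d+1}:\ r^2=\mathbf x'\cdot\mathbf x'\}.$$

Every point of $\mathcal C$ comes from a complex $w$ with $|w|^2\le C|\mathbf x'|$. For $d=2$ one takes square roots of $x'\pm iy$ whose product is $r$. For $d=3$ one factors the singular matrix $r+\mathbf x'\cdot\boldsymbol\sigma$, with $\boldsymbol\sigma$ the Pauli matrices, into a column and a row of equal norm. The series therefore converge locally uniformly on $\mathcal C$, and

$$|u_\epsilon(\mathbf x,r)|+|\chi(\mathbf x,r)|\le C\exp(C|\mathbf x|^\kappa). \tag{4.5}$$

### C. Complex radius and azimuth

Write $\mathbf x=R\mathbf n$, with $n_z=\tau$ and $n_x\pm in_y=\sqrt{1-\tau^2}\,e^{\pm i\varphi}$. For $d=2$ set $\tau=0$. If $n_x=(t+1/t)/2$, then

$$r=R\,(1-at/R)^{1/2}\,\bigl(1-a/(tR)\bigr)^{1/2}, \tag{4.6}$$

with principal roots. This is holomorphic for $|R|>a$ and for $n_x$ inside the ellipse $|t|=|R|/a$. For real $\tau\in[-1,1]$, convexity of the ellipse shows that this covers the region

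$$a/|R|<|e^{i\varphi}|<|R|/a. \tag{4.7}$$

The branch (4.6) is the one with ${\rm Re}(r/R)>0$.

Until the end of Section V, $\|\cdot\|$ denotes the $L^2$ norm on the unit sphere or circle. Let $\chi_m$ be the component of $\chi$ with $L_z=m$, and let $Q_m$ project on $L_z\ge m$. Cauchy's estimate in the annulus (4.7), together with Eq. (4.5), gives

$$\|\chi_m(R)\|\le C_s(a/|R|)^m,\qquad a<|R|\le s,\quad m\ge0. \tag{4.8}$$

Next consider the multipole series $1/r=\sum_\ell a^\ell R^{-\ell-1}\mathsf P_\ell(n_x)$. The Legendre polynomial $\mathsf P_\ell$ is bounded by one and changes $m$ by at most $\ell$. For $|R|\ge2a$ and $j<m$ we thus have the operator bounds

$$\left|\frac1r\right|\le\frac2{|R|},\qquad\left|\frac1r-\frac1R\right|\le\frac{2a}{|R|^2},\qquad\left\|Q_m\frac1r(1-Q_{j+1})\right\|\le\frac2{|R|}\left(\frac a{|R|}\right)^{m-j}. \tag{4.9}$$

Finally, for ${\rm Re}\,R>0$ and $|R|>a$, the function $v=R^{(d-1)/2}u_\epsilon$ satisfies

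$$-\frac12\partial_R^2v+\frac{\Lambda+c_d}{2R^2}v-\frac vr-(E+\omega L_z+i\epsilon)v=g. \tag{4.10}$$

Here $\Lambda\ge L_z^2$ is minus the angular Laplacian, $c_2=-1/4$ and $c_3=0$. The source $g=b_\epsilon R^{(d-1)/2}f$ decays exponentially in each sector $|\arg R|\le\theta<\pi/2$.

We shall use the Phragmén–Lindelöf principle in two forms, for sectors with a neighborhood of the vertex removed. A holomorphic function of finite order which is bounded on the boundary of a sufficiently narrow sector is bounded inside. A bounded holomorphic function is bounded by its supremum on the boundary. Both forms apply to functions with values in a Hilbert space.

## V. ABSENCE OF NONDECAYING STATES

### A. Decay along rotated rays

We first prove that, for every $\theta<\pi/2$ and every $q$,

$$\|\chi(R)\|\le C_{q,\theta}|R|^{-q},\qquad|\arg R|\le\theta,\quad|R|\ge2a. \tag{5.1}$$

Fix $0<\theta<\pi/2$ and $\epsilon>0$. We begin by showing that $v$ is bounded on the ray $R=\rho e^{i\theta}$, with a bound that may depend on $\epsilon$.

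Consider the contours $R=R_0+\lambda s$, with $s\ge0$ and $0\le\arg\lambda<\pi/2$. On them $|R|\ge R_0$. Choose $R_0$ so large that $W=1/r-c_d/(2R^2)$ satisfies $|W|\le\epsilon/2$ there. On each spherical harmonic, the Dirichlet operator

$$-\frac{\partial_s^2}{2\lambda^2}+\frac{\Lambda}{2(R_0+\lambda s)^2}-E-\omega L_z-i\epsilon$$

has its numerical range in ${\rm Im}\,\zeta\le-\epsilon$. Its adjoint has the conjugate property. It is therefore invertible, and the inverse has norm at most $1/\epsilon$. The direct sum of the inverses is holomorphic in $\lambda$ and strongly continuous up to real $\lambda$. A Neumann series includes $W$ and preserves these properties.

The function $v(R)-v(R_0)e^{R_0-R}$ vanishes at $R_0$ and satisfies Eq. (4.10) with another holomorphic, exponentially decaying source. For real $\lambda$ it is square integrable, so it is given by the inverse just constructed. On bounded intervals of $s$ it is holomorphic in $\lambda$, by Section IV. Uniqueness of analytic continuation extends the identity to complex $\lambda$. Hence

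$$\int_0^\infty\|v(R_0+se^{i\alpha})\|^2ds\le C_\epsilon,\qquad 0\le\alpha\le\theta',$$

for any fixed $\theta'\in(\theta,\pi/2)$. Integrate over $\alpha$ and apply the mean value inequality on a disc about $\rho e^{i\theta}$, of radius proportional to $\rho$. The result is $\|v(\rho e^{i\theta})\|^2\le C_\epsilon/\rho$ for large $\rho$.

We now obtain a bound uniform in $\epsilon$. With primes denoting $\partial_\rho$, Eq. (4.10) reads

$$\frac{e^{-2i\theta}}2\left(-v''+\frac{\Lambda v}{\rho^2}\right)-(E+\omega L_z+i\epsilon)v-\frac{e^{-i\theta}}\rho v=g+O(\rho^{-2})v. \tag{5.2}$$

Split $v=v_++v_-$, where $v_+$ contains the channels with $E+\omega m\ge0$. Choose phases

$$\alpha_-=\theta,\qquad\frac\pi2+\theta<\alpha_+<\min\left(\pi,\frac\pi2+2\theta\right).$$

Let $h$ be a real Lipschitz function with compact support in $[\rho_0,\infty)$. Multiply Eq. (5.2) by $e^{i\alpha_\pm}$, test it against $h^2v_\pm$, and take the real part.

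In both cases the kinetic and centrifugal terms acquire the positive factor $\cos(\alpha_\pm-2\theta)$, and $\epsilon$ acquires the positive factor $\sin\alpha_\pm$. For $v_+$, the channel energies contribute a nonnegative term, and the Coulomb term contributes $-\cos(\alpha_+-\theta)/\rho>0$. This covers a channel lying exactly at threshold. For $v_-$, the channel energies contribute at least a positive constant, which dominates $1/\rho$ at large $\rho$.

For large $\rho_0$ the $O(\rho^{-2})$ term is absorbed, and the Cauchy–Schwarz inequality gives

$$\int h^2\left(\|v'\|^2+\frac{\|v\|^2}\rho\right)d\rho\le C\int\left(h'^2\|v\|^2+h^2\rho\|g\|^2\right)d\rho. \tag{5.3}$$

The constant is independent of $\epsilon$, $h$ and $\rho_0$.

Take $h=\eta(\rho)\min(\rho,s)^q$, where $\eta$ rises smoothly from 0 to 1 on $[\rho_0,\rho_0+1]$. This weight is admissible because $v$ is bounded: a further cutoff between $s'$ and $2s'$ makes an error $O(1/s')$. The part $q^2h^2/\rho^2$ of $h'^2$ is absorbed on the left once $\rho_0$ is large. The part containing $\eta'$ is bounded uniformly in $\epsilon$, by Eq. (4.5). Letting $s\to\infty$, we find

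$$\int_{\rho_0+1}^\infty\rho^{2q}\left(\|v'\|^2+\|v\|^2/\rho\right)d\rho\le C_q.$$

Thus $\|v\|\le C_q\rho^{1-q}$ uniformly in $\epsilon$, and the bound passes to the limit $\epsilon\to0^+$.

The same argument with $\epsilon<0$ and all phases reversed treats the rays with $-\pi/2<\theta<0$. Here we use the equality of the two limits in Eq. (4.2), which a resonance of positive width does not share. The Phragmén–Lindelöf principle, applied to $R^q\chi$ in finitely many narrow sectors, now gives Eq. (5.1).

### B. High angular momenta

Next we show that Eq. (4.8) persists at large distances. For every $\theta<\pi/2$, every $q$, all $m\ge0$ and large $|R|$,

$$\|\chi_m(R)\|\le C_{q,\theta}(1+m)\left(\frac a{|R|}\right)^m|R|^{-q},\qquad|\arg R|\le\theta. \tag{5.4}$$

The reason is that open channels behave like closed ones when the rotation angle exceeds $\pi/4$, while the centrifugal barrier compensates for the weight $|R|^m$.

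We may assume $\pi/4<\theta<\pi/2$, so that $\gamma=-\omega\cos2\theta>0$. Let $v=R^{(d-1)/2}\chi$. On the rays $R=\rho e^{\pm i\theta}$,

$$-v''+\frac{\Lambda+c_d}{\rho^2}v-2e^{\pm2i\theta}(E+\omega L_z)v=2e^{\pm2i\theta}\frac vr. \tag{5.5}$$

Fix an integer $m_1\ge\max(1,2|E|/\omega)$. For $m\ge m_1$, and with a cutoff $\eta$ as above, define

$$h_m=(\rho/a)^m\rho^q,\qquad y_m=h_m\eta\,Q_mv,\qquad Y_m^2=\int\|y_m\|^2d\rho.$$

By Eq. (5.1) and Cauchy's estimates, $v$ and its radial derivatives decay faster than any power. Each $Y_m$ is therefore finite, and we may integrate by parts.

Apply $Q_m$ to the equation for $\eta v$, test against $h_m^2\eta Q_mv$, and take the real part. On the range of $Q_m$ we have $\Lambda\ge m^2$ and $E+\omega L_z\ge\omega m/2$. The left side is thus at least

$$\int\left[\|y_m'\|^2+\left(\gamma m+\frac{m^2-\frac14-(m+q)^2}{\rho^2}\right)\|y_m\|^2\right]d\rho.$$

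The numerator of the fraction is at least $-m(q+1)^2$. If $\rho_0^2\ge2(q+1)^2/\gamma$, the coefficient of $\|y_m\|^2$ is at least $\gamma m/2$.

On the right side, write

$$v=Q_mv+\sum_{j=m_1}^{m-1}v_j+(1-Q_{m_1})v.$$

The factor $(a/\rho)^{m-j}$ in Eq. (4.9) converts $h_m$ exactly into $h_j$. The first two pieces therefore contribute at most $(4/\rho_0)Y_m\sum_{j=m_1}^mY_j$. The last piece contributes at most $CY_m$, by Eq. (5.1).

There remain the terms containing derivatives of $\eta$, which are supported in $[\rho_0,\rho_0+1]$. By Eq. (4.8), the holomorphic functions $(R/a)^jv_j$ are bounded near this segment, uniformly in $j$. Cauchy's estimate gives $\|v_j\|+\|v_j'\|\le Cj(a/\rho)^j$ there. These terms thus contribute at most $CmY_m$. Altogether,

$$\int\|y_m'\|^2d\rho+\frac{\gamma m}2Y_m^2\le Y_m\left(\frac4{\rho_0}\sum_{j=m_1}^mY_j+Cm\right), \tag{5.6}$$

with $C$ independent of $m$.

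Choose also $\rho_0\ge\max(2a,16/\gamma)$. Then $Y_m\le\frac12\max_{j\le m}Y_j+C$, so the $Y_m$ are bounded. Equation (5.6) now gives $\int\|y_m'\|^2d\rho\le Cm$, and hence $\sup_\rho\|y_m\|\le Cm$.

For each $m$, the function $R^{m+q}a^{-m}v_m(R)$ is bounded in the region $|\arg R|\le\theta$, $|R|\ge\rho_0+1$, by Eq. (5.1). We have just bounded it by $Cm$ on the two rays. On the arc it is bounded by $C$, by Eq. (4.8). The Phragmén–Lindelöf principle gives Eq. (5.4) for $m\ge m_1$. The finitely many remaining values of $m$ are covered by Eq. (5.1).

### C. The complex line through the nucleus

Equation (5.4) allows us to sum the angular momentum series up to $|e^{i\varphi}|=|R|/a$. The limiting points $e^{i\varphi}=R/a$, $\tau=0$ lie on the line $x-iy=a$, $z=0$. On this line $r=0$, and $\chi$ is an entire function of $x+iy=R^2/a$. As $\arg R$ runs from $-\pi/2$ to $\pi/2$, this variable makes a full turn. Decay in all these directions will force $\chi$ to vanish.

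To treat a whole neighborhood of the line, put $\delta=a^2/R^2$. Let $\xi$ be the solution near 1 of

$$\xi+\frac\delta\xi=\frac{1+\delta-\sigma^2}{\sqrt{1-\tau^2}}.$$

It is holomorphic for small $\delta,\sigma^2,\tau^2$, and it equals 1 when $\sigma=\tau=0$. Expansion gives

$$\xi=1-\sigma^2+\tfrac12\tau^2+O\left[(|\delta|+|\sigma|^2+|\tau|^2)(|\sigma|^2+|\tau|^2)\right]. \tag{5.7}$$

Direct substitution shows that the point

$$x+iy=\frac{R^2}a\sqrt{1-\tau^2}\,\xi,\qquad x-iy=\frac{a\sqrt{1-\tau^2}}\xi,\qquad z=R\tau,\qquad r=R\sigma \tag{5.8}$$

lies on $\mathcal C$. Denote the value of $\chi$ there by

$$G(R,\sigma,\tau)=\sum_{j,k}G_{jk}(R)\sigma^j\tau^k.$$

For $d=2$ the variable $\tau$ is omitted throughout. The function $G$ is holomorphic for small $\sigma,\tau$ and for large $|R|$ *of any argument*. By Eqs. (4.5) and (5.8),

$$|G|\le\exp(C|R|^{2\kappa}),\qquad G(-R,-\sigma,-\tau)=G(R,\sigma,\tau). \tag{5.9}$$

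Take real values $0\le\tau\le\sigma$ and $0<\sigma\le\sigma_0$, with $\sigma_0$ small and $|R|$ large. By Eq. (5.7), $\frac12\le|\xi|\le1-\sigma^2/4$. Hence $e^{i\varphi}=R\xi/a$ lies in the annulus (4.7). Since $r/R=\sigma>0$, we are on the branch (4.6), and $G$ is the sum of the angular momentum series.

The terms with $m<0$ are bounded by Eq. (5.1), because $|e^{i\varphi}|\ge2$. For $m\ge0$ we use Eq. (5.4) and $\sum(1+m)(1-\sigma^2/4)^m=16\sigma^{-4}$. The measure on the sphere is $d\tau\,d\varphi$, so

$$\left(\int_0^\sigma|G(R,\sigma,\tau)|^2d\tau\right)^{1/2}\le C_{q,\theta}\,\sigma^{-4}|R|^{-q},\qquad|\arg R|\le\theta. \tag{5.10}$$

For $d=2$ the same bound holds for $|G|$ itself.

We now pass from this bound to the Taylor coefficients. The function

$$\tilde G(s,t)=s^5G(R,\sigma_0s,\sigma_0st)$$

has $L^2$ norm $O(|R|^{-q})$ on the unit square. For small $\sigma_0$ it is holomorphic on $|s|,|t|\le4$, and is bounded there by $e^M$ with $M=C|R|^{2\kappa}$. Its Taylor polynomial of degree $K=\lceil2M\rceil$ in each variable approximates it on the square within $Ce^M4^{-K}\le Ce^{-M}$. That polynomial therefore also has $L^2$ norm $O(|R|^{-q})$.

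A polynomial $p$ of degree $K$ on $[0,1]$ satisfies

$$\sup|p|\le(K+1)\|p\|_{L^2},\qquad\sup|p'|\le2K^2\sup|p|.$$

The first inequality follows by expansion in Legendre polynomials, and the second is Markov's inequality. Applying them in each variable bounds any fixed Taylor coefficient of $\tilde G$ by $|R|^{-q}$ times a power of $K$. This power does not depend on $q$, and $q$ is arbitrary. The coefficient of $s^{j+k+5}t^k$ is $\sigma_0^{j+k}G_{jk}$. Thus every $G_{jk}(R)$ decays faster than any power in each sector $|\arg R|\le\theta<\pi/2$.

By Eq. (5.9), $G_{jk}(-R)=(-1)^{j+k}G_{jk}(R)$, so the same decay holds in the opposite sector. Only two arbitrarily narrow sectors about the imaginary axis are left. Since $G_{jk}$ has finite order, the Phragmén–Lindelöf principle shows that $R^qG_{jk}$ is bounded in these too.

A function holomorphic outside a disc which decays faster than every power has a vanishing Laurent series. Hence all $G_{jk}$ vanish. The points (5.8) cover an open subset of $\mathcal C$. As an entire function of $w$, $\chi$ therefore vanishes identically. This contradicts $\langle f,\chi\rangle=1$ and proves (A).

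## VI. THE THRESHOLDS FOR LONG PULSES

We return to the coordinates of Eq. (2.1), and to norms in $L^2(\mathbb R^d)$.

### A. Complete ionization

By (A) and the Riemann–Lebesgue lemma, $e^{-iHT}\psi_0$ tends weakly to zero. For finite $N$ the projector $\Pi_N$ has finite rank, and Eq. (3.3) follows.

For $N=\infty$ we must also exclude an accumulation of population in ever higher Rydberg states. Let $D_N=\Pi_\infty-\Pi_N$. On its range $H_0<0$, so $\|\mathbf pu\|^2\le2\|r^{-1/2}u\|^2$. The operator $r^{-1/2}(H_0+3)^{-1/2}$ is compact, and $D_N\to0$ strongly. Hence $\|\mathbf pD_N\|\to0$, and

$$\delta_N=\left\|\left(H_0+\frac F\omega p_y\right)D_N\right\|\to0.$$

Let $V=e^{-2\pi iH/|\omega|}$. Over one period the evolution generated by $-\omega L_z$ is the identity, and $L_z$ commutes with $D_N$. Duhamel's formula therefore gives

$$\|D_N(V^\dagger-1)\|=\|(V-1)D_N\|\le2\pi\delta_N/|\omega|. \tag{6.1}$$

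It follows that $\sup_T\|D_Ne^{-iHT}\psi_0\|\to0$ as $N\to\infty$, for $\psi_0$ in the range of $V^\dagger-1$. This range is dense by (A), so the conclusion holds for every $\psi_0$. Equation (3.3) follows for $N=\infty$.

Because $\mathcal D$ is a common core, $H$ depends continuously on $(F,\omega)$ in the strong resolvent sense. Hence $P_N(T)$ is continuous in these parameters at fixed $T$. A duration for which $P_N>0.1$ at one point thus works in a neighborhood of that point. A finite covering bounds $T10\%$ on compact sets. Finally, Eq. (3.3) implies $F10\%(T)\le F$ for any given $F>0$, once $T$ is large. This proves (B).

### B. Power law for the amplitude threshold

Here we combine (A) with the perturbation theory of rotated Hamiltonians [10,19]. Fix $\theta=\pi/8$ and let

$$H_0(\theta)=e^{-2i\theta}\frac{p^2}2-\frac{e^{-i\theta}}r,\qquad H(\theta)=H_0(\theta)-\omega L_z+\frac F\omega e^{-i\theta}p_y.$$

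The spectrum of $H_0(\theta)$ consists of the atomic levels and the ray $e^{-2i\theta}[0,\infty)$. Moreover, $\|\mathbf p(H_0(\theta)-\zeta)^{-1}\|=O(|\zeta|^{-1/2})$ for large $\zeta$ with ${\rm Im}\,\zeta\ge-1$. This holds because such $\zeta$ stay at a fixed angle from the ray, and the potential has form bound zero.

Let $E_0=E_{n_0}-\omega m_0$. By assumption, $E_0+\omega m\ne0$ for all $m$. Decomposition into blocks of fixed $m$ shows that $E_0$ is an isolated eigenvalue of $H_0(\theta)-\omega L_z$, of finite multiplicity. It also shows that $\mathbf p(H_0(\theta)-\omega L_z-\zeta)^{-1}$ is uniformly bounded on a small circle $|\zeta-E_0|=b$ and on the half-plane ${\rm Im}\,\zeta\ge b/2$. On these sets the Neumann series in $F$ converges for small $F$.

Let $\phi,\phi'$ be joint eigenstates of $H_0$ and $L_z$, and let $\phi(\theta)$ denote the rotated state. By analytic perturbation theory, near $(\zeta,F)=(E_0,0)$,

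$$S_{\phi\phi'}(\zeta,F)=\langle\phi(-\theta),(H(\theta)-\zeta)^{-1}\phi'(\theta)\rangle=\frac{A(\zeta,F)}{D(\zeta,F)}. \tag{6.2}$$

Here $A$ is analytic, and $D$ is a monic polynomial in $\zeta$ with coefficients analytic in $F$. We cancel common factors. The functions $A$ and $D$ then have no common zero for small $F\ne0$.

For real $F$ and ${\rm Im}\,\zeta>0$, Eq. (6.2) equals $\langle\phi,(H-\zeta)^{-1}\phi'\rangle$. To see this, restrict the coupling to $|m|\le M$. On that subspace $L_z$ is bounded, and the usual dilation argument gives the equality for $\zeta$ far to the left. By analyticity it holds for ${\rm Im}\,\zeta>b/2$. As $M\to\infty$, the rotated Neumann series converges term by term, with a uniform geometric bound. The unrotated operators converge on the core $\mathcal D$, so their resolvents converge strongly. The equality thus holds for $H$, and it extends to the remaining $\zeta$ by continuation.

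A real zero of $D$ at small $F>0$ would be a pole of this matrix element, and hence an eigenvalue of $H$. By (A) there is none. Each zero $\zeta_j(F)$ is a convergent series in a fractional power of $F$. Its imaginary part is a series of the same kind which does not vanish identically. So $|{\rm Im}\,\zeta_j(F)|$ is bounded below by a power of $F$. Consequently $S_{\phi\phi'}$ and its $\zeta$ derivative are $O(F^{-\nu})$ on a fixed real interval about $E_0$, for some $\nu>0$.

On this interval, Stone's formula gives the mixed spectral density of $\phi$ and $\psi_0$ as $(S_{\phi\psi_0}-\overline{S_{\psi_0\phi}})/2\pi i$. Let $\eta$ be a smooth cutoff supported in the interval and equal to 1 near $E_0$. One integration by parts yields

$$|\langle\phi,e^{-iHT}\eta(H)\psi_0\rangle|\le CF^{-\nu}/T.$$

Also, $\|(1-\eta(H))\psi_0\|\le C\|(H-E_0)\psi_0\|\le CF$. Summing over a basis of the finite-dimensional range of $\Pi_N$ proves Eq. (3.4).

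The upper bound in Eq. (3.5) follows by taking $F$ to be a large multiple of $T^{-1/\nu}$. The lower bound follows from

$$P_N(T)\le\|(e^{-i(H-E_0)T}-1)\psi_0\|^2\le(FT/\omega)^2\|p_y\psi_0\|^2.$$

This proves (C).

## VII. SUMMARY AND CONCLUSIONS

We have shown that a hydrogen atom in a circularly polarized field ionizes completely, in two and in three dimensions. The result holds for every nonzero amplitude and frequency, for both helicities and for every initial state.

This determines the behavior of the thresholds of Ref. [3] beyond the reach of diagonalization. The $T10\%$ curves which leave the numerically accessible range have no divergences. This applies to the localized regime, to the classically stable regime of circular states, and to the strong suppression found near $\omega_0=2.8$. Likewise, the fluctuating widths of the wavepackets of Ref. [6] never reach zero.

The ratio of the prediction (3.2) to the exact amplitude threshold, found to be about 2 at 500 cycles [3], grows without bound with the pulse duration. Under the assumptions of (C) it grows at least as a power of $T$. No constant correction factor can therefore make Eq. (3.2) an infinite-time threshold. Photonic localization can delay ionization by many orders of magnitude, but it cannot prevent it.

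Our argument gives no numerical values for the exponent $\nu$ or for the constants in Eq. (3.5), so it does not replace the computation of thresholds at a given laboratory pulse length. It also relies on circular polarization, which ties the number of absorbed photons to the centrifugal barrier in Section V B. Linear and elliptical polarization are not covered.
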